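\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\Ex{{\mathbb E}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\qed{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alem}{Lemma}[section]

\title{Localization in two dimensions\\ and a complete Hall staircase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bulk and edge Hall conductance are quantized and equal when the Fermi energy lies in a mobility gap. In a disordered plane every energy is expected to do so, apart from isolated ones. We prove this for a two-band Chern insulator with independent Cauchy potentials, of any strength, on one of its orbitals. Exponential dynamical localization holds at all energies but three, and both conductances are step functions of the electron density. The same theorem yields exponential dynamical localization at all energies, and for every strength of the disorder, in the two-dimensional Anderson model with Cauchy potential. The proof compares the sample with a resistor network. Restoring phase coherence lowers the Dirichlet form of that network, and it does so by a definite amount on each length scale on which the sample still conducts.
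\end{abstract}

\section*{The model and the result}

Theorems which equate bulk and edge Hall conductance make a hypothesis on the Fermi energy. It must lie in a spectral gap \cite{KRS,EG} or, as needed for a plateau, in a mobility gap \cite{EGS}. They leave open for which energies this is so. The staircase seen in experiments suggests, and scaling theory \cite{AALR,Kh} predicts, that in two dimensions the hypothesis fails only at isolated energies. We prove this prediction for a class of random Hamiltonians, with no condition on the strength of the disorder.\\

On $\ell^2(\ZZ^2;{\mathbb C}^n)$ let
\begin{equation}
H=H_0+\lambda\sum_{x\in\ZZ^2}\omega_x|x,e\rangle\langle x,e|\;.
\label{eq:H}
\end{equation}
Here $\lambda>0$, the orbital $e\in{\mathbb C}^n$ is a unit vector, and the $\omega_x$ are independent with the Cauchy density $1/\pi(1+\omega^2)$. The operator $H_0$ is translation invariant and of short range. We require of its Bloch matrix that
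\begin{equation}
k\mapsto\langle e,(H_0(k)-\zeta)^{-1}e\rangle\quad\hbox{is even for all }\zeta\notin\RR\;.
\label{eq:rec}
\end{equation}
This follows from time reversal symmetry, but also from an inversion symmetry which fixes $e$. The {\it critical energies} are those of the Bloch waves which avoid the disorder:
\[
\Sigma=\{E\mid H_0(k)\psi=E\psi\hbox{ for some real $k$ and some }0\ne\psi\perp e\}\;.
\]
A bounded open interval $\Delta$ is a {\it mobility gap} if for some $C,\mu>0$
\begin{equation}
\Ex\sup_f\|f(H)(x,y)\|\le C\e^{-\mu|x-y|}\;,
\label{eq:mg}
\end{equation}
where $f$ ranges over the Borel functions with $|f|\le1$ which are constant on each component of $\RR\setminus\Delta$.

\begin{thm}\label{thm1}
Assume (\ref{eq:rec}). For every $\lambda>0$, every energy $E\notin\Sigma$ lies in a mobility gap. In particular, the spectrum of $H$ outside $\Sigma$ is almost surely pure point, with exponentially decaying eigenfunctions.
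\end{thm}

Let $\nu(E)$ be the electron density at Fermi energy $E$, and let $\sigma_B,\sigma_E$ be the bulk and the edge Hall conductance. Their definitions are recalled below.

\begin{thm}\label{thm2}
Let $n=2$, $e=(1,0)$ and, with the Pauli matrices $\tau_j$,
\begin{equation}
H_0(k)=\tau_1\sin k_1+\tau_2\sin k_2+\tau_3(m+\cos k_1+\cos k_2)\;.
\label{eq:qwz}
\end{equation}
For all $m\in\RR$ and $\lambda>0$:

i) $\nu$ is a homeomorphism of $\RR$ onto $(0,2)$.

ii) An energy lies in a mobility gap if and only if it differs from $-m-2$, $-m$ and $-m+2$.

iii) At each such Fermi energy $E$, almost surely,
\begin{equation}
2\pi\sigma_B=2\pi\sigma_E=
\begin{cases}
+1\;,&(-m-2<E<-m)\;,\\
-1\;,&(-m<E<-m+2)\;,\\
0\;,&(|E+m|>2)\;.
\end{cases}
\label{eq:stair}
\end{equation}
\end{thm}

\noindent
{\bf Remarks.} 1) By (i) the model has no spectral gap, and the critical energies carry no density. Its plateaus thus cover all densities but three. The operator (\ref{eq:qwz}) is the Chern insulator of \cite{QWZ}.

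2) For $n=1$ the set $\Sigma$ is empty, and (\ref{eq:rec}) says that $H_0$ is real. Theorem~\ref{thm1} then asserts exponential dynamical localization of the two-dimensional Anderson model with Cauchy potential (the Lloyd model \cite{Ll}), at all energies and however weak the disorder.

3) The proof needs both the Cauchy law and (\ref{eq:rec}). The latter makes the scattering between impurities reciprocal, even when $H$ breaks time reversal. The transitions in (\ref{eq:stair}) may therefore be of a different universality class than those of a disordered Landau band, about which we make no claim. Nor do we estimate the localization length.\\

That mobility gaps produce plateaus was shown in \cite{BES,AG}. Their existence has been established at large disorder or near band edges \cite{FS,AM,CH,W}, and away from the transition in a network model \cite{ABJ}. Localization must fail somewhere between two different plateaus \cite{GKS,PRR}, but these results leave an interval of energies undecided. Closest to Theorem~\ref{thm2} is \cite{DMP}, on point impurities in a strong magnetic field. There the lowest bands are localized except at the Landau levels. Those levels remain macroscopically degenerate, so that whole intervals of densities are excluded.

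Closest to Remark~2 is the recent preprint \cite{OAI}, which announces pure point spectrum for the nearest neighbor Anderson model with uniformly distributed potential, at every disorder. Theorem~\ref{thm1} concerns another distribution, and its conclusion is stronger: (\ref{eq:mg}) holds around each individual energy. It is this form of localization that the theory of the Hall conductance requires. We know \cite{OAI} only from its abstract, do not use it, and cannot compare the methods.\\

It remains to fix the hypotheses and the notation. We assume $H_0=H_0^*$ and $\|H_0(x,y)\|\le C\e^{-\mu|x-y|}$, where $|x|$ is the maximum norm. Let $P$ be the spectral projection of $H$ onto $(-\infty,E]$, and let $\chi_j$ be the characteristic function of $\{x_j<0\}$. Then $\nu(E)=\Ex\tr P(0,0)$ and, following \cite{EGS},
\begin{align*}
\sigma_B&=-\i\tr P\bigl[[P,\chi_1],[P,\chi_2]\bigr]\;,\\
\sigma_E&=-\lim_{T\to\infty}\lim_{a\to\infty}\frac{\i}{2T}\int_0^T\!dt\,
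\tr g'(H_a)\bigl\{[H_a,\chi_1],\e^{\i tH_a}\chi_2\e^{-\i tH_a}\bigr\}\;.
\end{align*}
Here $H_a$ is the restriction of $H$ to $\{x_2\ge-a\}$, and $g$ is a smooth function falling from $1$ to $0$ within a mobility gap around $E$. In a spectral gap these reduce to the conductances of \cite{EG}.

We write $\Lambda_L=\{x\in\ZZ^2\mid|x|\le L\}$, $1_X$ for the projection onto a set $X$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The constants $C,\mu>0$ may change from line to line.

\section*{Idea and outline of the proof}

The phases $z_x=(\omega_x+\i)/(\omega_x-\i)$ are independent and uniform on the circle. They allow us to trade $H$ for a scattering problem, as in \cite{Ll,FGP,Br}. Let $Z$ be multiplication by $z_x$, let $\iota\delta_x=|x,e\rangle$, and set
\begin{equation}
G_0=(H_0-\i\lambda\iota\iota^*-E-\i\eta)^{-1}\;,\qquad S=1+2\i\lambda\iota^*G_0\iota\;.
\label{eq:S}
\end{equation}
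For $\eta>0$ the resolvent $G=(H-E-\i\eta)^{-1}$ is then
\begin{equation}
G=G_0+2\i\lambda G_0\iota(Z+ZKZ)\iota^*G_0\;,\qquad K=(1-SZ)^{-1}S\;.
\label{eq:G}
\end{equation}
For $\eta=0$ and $E\notin\Sigma$, the operator $S$ is the scattering matrix of the sample with each impurity replaced by a lead. It is unitary and, by (\ref{eq:rec}), symmetric.

We thus call a {\it network} a unitary $S$ on $\ell^2(\cN)$ with $S_{ab}=S_{ba}$. The elements of $\cN\subset\ZZ^2$ are its {\it open channels}. The network is {\it homogeneous} if $\cN=\ZZ^2$ and $S$ is a convolution with $\|S\|_\mu:=\sum_x|S_{0x}|\e^{\mu|x|}<\infty$ for some $\mu>0$.

To {\it close} a finite set $\cC\subset\cN$ means to feed its output back in, multiplied by independent uniform phases. On $O=\cN\setminus\cC$ this leaves, almost surely, the network
\begin{equation}
S^\cC=S_{OO}+S_{O\cC}Z(1-S_{\cC\cC}Z)^{-1}S_{\cC O}\;.
\label{eq:close}
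\end{equation}
Indeed, $S^\cC$ is symmetric, and it is isometric because $|z_x|=1$. The channels may equally be closed one at a time, in any order. Closing $y$ gives
\begin{equation}
S'_{ab}=S_{ab}+wS_{ay}S_{by}\;,\qquad w=\frac{z}{1-sz}\;,\qquad s=S_{yy}\;.
\label{eq:one}
\end{equation}
We set $c=c_y=1-|s|^2=\sum_{a\ne y}|S_{ay}|^2$. A closed channel is understood to be removed from every set to which it belonged.

For a real, finitely supported function $h$ let
\[
\cD(h)=\frac12\sum_{a,b\in\cN}|S_{ab}|^2(h_a-h_b)^2\;,\qquad
J_y(h)=\sum_{a\in\cN}|S_{ay}|^2(h_a-h_y)\;.
\]
If each lead $a$ is held at the potential $h_a$, as in \cite{Bu}, these are the dissipated power and the current drawn by the lead $y$. The {\it loss} upon closing $\cC$ is
\[
\Phi_S(\cC;h)=\cD_S(h)-\Ex\,\cD_{S^\cC}(h)\;.
\]
We drop the subscript when the network is clear.

We need one more operation. The number $\xi=cw-\bar s$ has modulus one, and its density relative to the uniform law is $c/|1+s\xi|^2\ge c/4$. In terms of it, $S'_{ab}=S^\sharp_{ab}+\xi S^\sharp_{ay}S^\sharp_{by}$, where for $a,b\ne y$
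\[
S^\sharp_{ab}=S_{ab}+\bar s\,S_{ay}S_{by}/c\;,\qquad
S^\sharp_{ay}=S^\sharp_{ya}=S_{ay}/\sqrt c\;,\qquad S^\sharp_{yy}=0\;.
\]
Since $S'$ is unitary for every $\xi$, so is $S^\sharp$. It is the network in which the lead $y$ is perfectly matched.

Split the law of $\xi$ into $c/4$ times the uniform law and a remainder. A {\it trial} at $y$ succeeds with probability $c/4$, and then replaces $S$ by $S^\sharp$, leaving $y$ open. Otherwise it closes $y$, with $\xi$ drawn from the normalized remainder. A trial, followed in case of success by a closing of $y$, thus reproduces the law of $S'$. By a {\it move} we mean a closing of one channel or a trial.

\begin{lem}\label{lm3}
i) Closing $y$ lowers $\cD(h)$ in the mean by $\gamma_y(h):=J_y(h)^2/c_y$. Hence $\Phi(\cC;h)$ is the expected sum of these terms, in whichever order $\cC$ is closed.

ii) A move at $y\in\cC$ preserves the mean of $S_{ab}$ for $a,b\ne y$. It does not increase the means of $\cD(h)$ and of $\Phi(\cC;h)$.
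\end{lem}

So coherence can only impair conduction. Take a uniform field, $h_L(x)=x_j\chi(x/L)$, with $j\in\{1,2\}$ and a fixed Lipschitz function $0\le\chi\le1$ which equals $1$ for $|x|\le2$ and $0$ for $|x|\ge3$. Since $\cD(h_L)\le CL^2$, only a finite amount can be lost per unit area. Little of it is left for large length scales:

\begin{lem}\label{lm4}
Let $S$ be homogeneous and $\ell=\lfloor\sqrt L\rfloor$. Let $\Gamma\subset\Lambda_L$ be a union of translates of $\Lambda_\ell$ at mutual distances $\ge\sqrt\ell$, with $|\Gamma|/|\Lambda_L|\to1$ as $L\to\infty$. Then
\[
\Ex\,\Phi_{S^\Gamma}(\Lambda_L\setminus\Gamma;h_L)=o(L^2)\;.
\]
\end{lem}

The idea of exploiting the convergence of an almost additive energy is taken from homogenization theory \cite{AS}. We shall see that Lemma~\ref{lm4} is incompatible with conduction on the scale $L$. First, a conductance spread over many channels can be concentrated on a single one.

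\begin{lem}\label{lm5}
Given $\kappa,W>0$ there is $\kappa'>0$ with the following property. Let $A,Y\subset\cN$ be disjoint, $A$ finite, and
\[
\|1_YS1_A\|_2^2\ge\kappa\;,\qquad\cD(1_A)\le W\;.
\]
Then there is a finite sequence of moves in $A$, each chosen according to the outcome of the previous ones, after which, with probability at least $\kappa'$, a single channel $a\in A$ is open and $\|1_YS\delta_a\|\ge\kappa'$.
\end{lem}

Second, two well coupled channels at different potentials force a definite loss. This is a relative of the Bogoliubov inequality behind \cite{MW}, and like it calls for a cutoff $\varphi$ of bounded energy.

\begin{lem}\label{lm6}
Given $\kappa,W>0$ there is $\gamma>0$ with the following property. Let $\cC\subset\cN$ be finite and $a,b\in\cC$. Let $|h|,|\varphi|\le1$, with $\varphi_a=\varphi_b=1$ and $\varphi=0$ on $\cN\setminus\cC$. If
\[
|S_{ab}|\ge\kappa\;,\quad|h_a-h_b|\ge\kappa\;,\quad\cD(\varphi)\le W\;,\quad
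\|(1-\varphi)S\delta_b\|\le\kappa^2/2\;,
\]
then $\Phi(\cC;h)\ge\gamma$.
\end{lem}

Together, Lemmas~\ref{lm4}--\ref{lm6} make large annuli opaque.

\begin{lem}\label{lm7}
Let $S$ be homogeneous and $t_R=\|1_{\Lambda_{2R}^c}S^{\Lambda_{2R}\setminus\Lambda_R}1_{\Lambda_R}\|_2$. Then $\Ex\,t_R\to0$ as $R\to\infty$.
\end{lem}

The transmissions of nested annuli essentially multiply. This gives a decay faster than any power, which the fractional moment method \cite{AM,ASFH} improves to an exponential one.

\begin{lem}\label{lm8}
Let $S_0$ be a homogeneous network with $\|S_0\|_{\mu_0}<\infty$. There are $\varepsilon,C,\mu>0$ such that
\begin{equation}
\Ex|K(x,y)|^{1/4}\le C\e^{-\mu|x-y|}
\label{eq:K}
\end{equation}
for all convolutions $S$ with $\|S\|<1$ and $\|S-S_0\|_{\mu_0}\le\varepsilon$.
\end{lem}

The last two lemmas lead back to $H$. They rest on known arguments and are proved in the appendix.

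\begin{lem}\label{lm9}
i) For $\eta>0$ we have $\|S\|<1$, (\ref{eq:G}) and $\Ex\,G=G_0$.

ii) Let $E_0\notin\Sigma$. As $E+\i\eta\to E_0$, the operator (\ref{eq:S}) tends to a homogeneous network in some norm $\|\cdot\|_{\mu_0}$. If (\ref{eq:K}) holds uniformly for $E+\i\eta$ near $E_0$, $\eta>0$, then $E_0$ lies in a mobility gap.
\end{lem}

\begin{lem}\label{lm10}
i) For $E\notin\Sigma$, $2\pi\sigma_B=2\pi\sigma_E$ is almost surely a non-random integer.

ii) For (\ref{eq:qwz}), $\sigma_B$ is constant on any mobility gap, and along any path of parameters $(m,\lambda,E)$, $\lambda\ge0$, on which $H_0(k)-\i\lambda ee^*-E$ is invertible for all real $k$.
\end{lem}

\noindent
{\bf Proof} of Theorem~\ref{thm1}. Combine Lemmas~\ref{lm8} and \ref{lm9}. That (\ref{eq:mg}) implies the spectral statement is standard \cite[Chapter~7]{AW}.\qed

\noindent
{\bf Proof} of Theorem~\ref{thm2}. Write $H_0(k)=d(k)\cdot\tau$. The function in (\ref{eq:rec}) is $(\zeta+d_3)/(|d|^2-\zeta^2)$, which is even. The vector $(0,1)$ is an eigenvector exactly when $k\in\{0,\pi\}^2$, with eigenvalue $-d_3(k)$. Hence $\Sigma=\{-m-2,-m,-m+2\}$.

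By Lemma~\ref{lm9}, the measure $d\nu$ has the Stieltjes transform $(2\pi)^{-2}\int\tr G_0(k)\,d^2k$. We have $\eta\|G_0(k)\|\le1$, and for each $E$ the matrix $G_0(k)$ stays bounded as $\eta\downarrow0$, except at finitely many $k$. So $d\nu$ has no atoms. Off $\Sigma$ its density is $\lambda\pi^{-1}(2\pi)^{-2}\int\|G_0(k)e\|^2d^2k>0$. This proves (i).

Let $E\notin\Sigma$. Move $E$ to $0$ while keeping $M=m+E$ fixed, and then move $\lambda$ to $0$. By Lemma~\ref{lm10}, $2\pi\sigma_B$ equals its value for the clean model of mass $M$ at Fermi energy $0$. That value is the degree of $d/|d|$, i.e.\ the sum of $\cos k_1\cos k_2$ over those $k\in\{0,\pi\}^2$ at which $d_3>0$. This gives (iii). As $\sigma_B$ jumps at each point of $\Sigma$, none of them lies in a mobility gap, whence (ii).\qed

\section*{The details}

If $c_y=0$, the channel $y$ is decoupled and a move merely deletes it. We then read all quotients by $c_y$ as $0$. Otherwise $w$ in (\ref{eq:one}) is analytic in $z$ on the closed unit disk, and
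\begin{equation}
\Ex\,w=\Ex\,w^2=0\;,\qquad|w|^2=\frac{1+sw+\bar s\bar w}{c}\;,\qquad\Ex|w|^2=\frac1c\;.
\label{eq:w}
\end{equation}
Consequently,
\begin{equation}
\Ex\,S'_{ab}=S_{ab}\;,\qquad\Ex|S'_{ab}|^2=|S_{ab}|^2+|S_{ay}|^2|S_{by}|^2/c\;.
\label{eq:star}
\end{equation}
The second identity is the star--mesh transformation of resistor networks.\\

\noindent
{\bf Proof} of Lemma~\ref{lm3}. i) Let $p_a=|S_{ay}|^2$ for $a\ne y$, so that $\sum_ap_a=c$. By (\ref{eq:star}) the mean change of $\cD(h)$ is
\[
\frac1{2c}\sum_{a,b\ne y}p_ap_b(h_a-h_b)^2-\sum_{a\ne y}p_a(h_a-h_y)^2=-\frac{J_y(h)^2}{c}\;.
\]

ii) For a closing the claims follow from (\ref{eq:star}) and (i). Consider a trial, and complete it to a closing. The completion preserves the means of the $S_{ab}$, so the trial does as well. In $S^\sharp$ the channel $y$ has coupling $1$ and current $J_y/c$. The completion therefore lowers the mean of $\cD(h)$ by $(c/4)(J_y/c)^2=\gamma_y/4$, and the trial lowers it by $3\gamma_y/4$. Finally, a move does not alter the law of the network obtained by closing all of $\cC$ afterwards. So $\Phi(\cC;h)$ decreases in the mean by as much as $\cD(h)$ does.\qed

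All locality estimates will come from the next lemma.

\begin{lem}\label{lm11}
Let $X,Y\subset\cN\setminus\cC$, and extend $S^\cC$ by zero. Then
\begin{align}
\Ex\|(S^\cC-S)1_Y\|_2^2&=2\|1_\cC S1_Y\|_2^2\;,\label{eq:loc1}\\
\Ex\|1_XS^\cC1_Y\|_2^2&\le\|1_{X\cup\cC}S1_Y\|_2^2\;.\label{eq:loc2}
\end{align}
By symmetry, $X$ and $Y$ may be interchanged on the right side of (\ref{eq:loc2}).
\end{lem}

\noindent
{\bf Proof.} For $y\in Y$, the unit vector $S^\cC\delta_y$ has the mean $1_{\cN\setminus\cC}S\delta_y$. Its variance is thus $\|1_\cC S\delta_y\|^2$. Both claims follow by summing over $y$.\qed

\noindent
{\bf Proof} of Lemma~\ref{lm4}. At first let $\ell^2\le L\le\ell^4$, and let $\Gamma\subset\Lambda_L$ be any union of translates of $\Lambda_\ell$ (cells) at mutual distances $\ge\sqrt\ell$. For $y\in\Lambda_L$ let $\Gamma_y$ be the cell at distance $<\sqrt\ell/2$ from $y$, or $\varnothing$ if there is none.

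Let $\cC\subset\Gamma\setminus\{y\}$ and $u=S^{\cC\cap\Gamma_y}\delta_y$. If $X$ has distance $\ge\sqrt\ell/2$ from $\Gamma_y\cup\{y\}$, then
\begin{equation}
\Ex\|1_Xu\|^2=O(\ell^{-\infty})\;,\qquad\Ex\|S^\cC\delta_y-u\|^2=O(\ell^{-\infty})\;.
\label{eq:cell}
\end{equation}
The first bound is (\ref{eq:loc2}). The second is (\ref{eq:loc1}) for the network $S^{\cC\cap\Gamma_y}$, combined with the first for $X=\cC\setminus\Gamma_y$.

The quantity $\gamma_y(h)$ depends on the network only through its column $y$. As a function of that column it is Lipschitz on the unit ball, with constant $C\|h\|_\infty^2$. Within distance $\ell$ of a cell, $h_L$ differs by a constant from the corresponding translate of $h_\ell$. Closing $\Gamma$ cell by cell, we thus obtain from Lemma~\ref{lm3} and (\ref{eq:cell})
\begin{equation}
\Phi(\Gamma;h_L)=|\Gamma|\,\phi_\ell+O(\ell^{-\infty})\;,\qquad
\phi_\ell:=\Phi(\Lambda_\ell;h_\ell)/|\Lambda_\ell|\;.
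\label{eq:add}
\end{equation}
Here $0\le\phi_\ell\le\cD(h_\ell)/|\Lambda_\ell|\le C$. Moreover,
\begin{equation}
\Phi(\Lambda_L;h_L)-\Phi(\Gamma;h_L)=\Ex\,\Phi_{S^\Gamma}(\Lambda_L\setminus\Gamma;h_L)\ge0\;.
\label{eq:rest}
\end{equation}
A periodic arrangement of cells therefore gives $\phi_L\ge\phi_\ell-C\ell^{-1/2}$. By iteration along $\ell,\ell^2,\ell^4,\dots$ this extends, with a larger $C$, to all $L\ge\ell^2$. Hence $\liminf\phi_L\ge\limsup\phi_\ell$, and the sequence converges. The lemma now follows from (\ref{eq:add}) and (\ref{eq:rest}).\qed

\noindent
{\bf Proof} of Lemma~\ref{lm5}. Let $O=\cN\setminus A$. For the open channels $y\in A$ of the current network define $0\le\beta_y\le\alpha_y\le1$ by
\[
\alpha_yc_y=\|1_OS\delta_y\|^2\;,\qquad\beta_yc_y=\|1_YS\delta_y\|^2\;,
\]
and set
\[
N=\sum_yc_y\;,\qquad T=\sum_y\alpha_yc_y=\cD(1_A)\;,\qquad U=\sum_y\beta_yc_y\;.
\]
We close the channels of $A$ one by one, each time choosing one with the smallest $\alpha_y$. Then $\alpha:=\alpha_y\le T/N$. Primes denote the values after such a step. We claim that
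\begin{equation}
\begin{gathered}
\Ex\,T'=T-\alpha^2c\;,\qquad\Ex\,U'=U-\alpha\beta c\;,\\
\Ex\,N'\le N-c\;,\qquad\operatorname{Var}T'\le8\alpha^2c\;.
\end{gathered}
\label{eq:drift}
\end{equation}
Indeed, for $x\in O$ we have $\|1_AS\delta_x\|^2=1-\|1_OS\delta_x\|^2$, which by (\ref{eq:star}) decreases in the mean by $\alpha|S_{xy}|^2$. Summing over $O$, resp.\ $Y$, gives the first two relations. The third holds because $\Ex|S'_{xx}|^2\ge|S_{xx}|^2$. For the last, let $r=S_{OO}$ and $u=1_OS\delta_y$. Then $T=\tr(1-rr^*)$ and $r'=r+wuu^T$, so that by (\ref{eq:w})
\[
T'-T=-\alpha^2c-2\Re\bigl[w\,(u^Tr^*u+s\alpha^2c)\bigr]\;.
\]
The factor multiplying $w$ has modulus at most $2\alpha c$. This proves (\ref{eq:drift}).

Below, $\sum$ runs over the steps, and $T_0\le W$, $U_0\ge\kappa$ are the initial values. Since $T=U=0$ at the end,
\[
\Ex\sum\alpha^2c=T_0\;,\qquad\Ex\sum\alpha\beta c=U_0\;.
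\]
Let $\delta=\kappa/6W$ and $f(T,N)=\max_{0\le\rho\le\delta}(2\rho T-\rho^2N)\ge0$. The maximum is attained at $\rho=\min(T/N,\delta)$. Using this $\rho$ also after the step, we find
\[
\Ex f(T',N')\ge f(T,N)-2\delta\alpha^2c+\rho^2c\;.
\]
As $f=0$ at the end, $\Ex\sum\rho^2c\le2\delta T_0$.

Call a step {\it good} if $\beta\ge\delta^2$. If $\alpha\le\delta$, then $\alpha\le\rho$ and so $\alpha\beta c\le\rho^2c$. If $\alpha>\delta$ and the step is not good, then $\alpha\beta c\le\delta\alpha^2c$. Hence
\[
\Ex\sum_{\rm good}c\ge\Ex\sum_{\rm good}\alpha\beta c\ge U_0-3\delta T_0\ge\kappa/2\;.
\]

Now realize each step as a trial followed by its completion. Let $j$ be the number of good steps whose trial succeeds, so that $\Ex j\ge\kappa/8$. Let $T_1$ be the value of $T$ once the first of them is completed ($T_1=0$ if $j=0$). On good steps $c\le\delta^{-4}\alpha^2c$, so the conditional mean of the number of later ones is at most $\delta^{-4}T_1$. By (\ref{eq:drift}), $T^2+8T$ is a supermartingale, whence $\Ex\,T_1^2\le W^2+8W$. Therefore
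\[
\kappa/8\le\Ex\bigl[1_{j\ge1}(1+\delta^{-4}T_1)\bigr]
\le{\mathbb P}(j\ge1)^{1/2}\bigl(1+\delta^{-4}(W^2+8W)^{1/2}\bigr)\;.
\]
This bounds ${\mathbb P}(j\ge1)$ from below in terms of $\kappa$ and $W$.

The required sequence of moves follows this procedure up to the first successful trial in a good step, at a channel $a$, say. At that moment $\|1_YS\delta_a\|^2=\beta_a\ge\delta^2$. We leave $a$ open and close the rest of $A$. By (\ref{eq:star}) the mean of $\|1_YS\delta_a\|^2$ does not decrease. Being at most $1$, that quantity ends up $\ge\delta^2/2$ with conditional probability at least $\delta^2/2$.\qed

\noindent
{\bf Proof} of Lemma~\ref{lm6}. Let $M=M(h)=ShS^*$ on $\ell^2(\cN)$. Then $\|M\|\le1$ and $M_{yy}=h_y+J_y$. Upon closing $y$ we have, for $p,x\ne y$,
\begin{equation}
M'_{px}-M_{px}=S_{py}\overline{S_{xy}}\,J_y/c+w\,S_{py}\overline{V_x}+\bar w\,\overline{S_{xy}}\,V_p\;,
\label{eq:M}
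\end{equation}
where $V_x=V_x(h)=M_{xy}+\bar s\,S_{xy}J_y/c$. To see this, note that neither side changes when a constant is added to $h$. So let $h_y=0$, insert (\ref{eq:one}) in $M'=S'hS'^*$, and use (\ref{eq:w}) for $|w|^2$.

We close $\cC\setminus\{a,b\}$ in some fixed order, and mark the quantities of the resulting network by a hat. Set $\Phi=\Phi(\cC;h)$. Below, $o(1)$ denotes a bound which depends only on $\kappa,W,\Phi$ and vanishes as $\Phi\to0$.

\smallskip
1) We claim that
\begin{equation}
\Ex\,\widehat J_a^{\,2}\le\Phi\;,\qquad\Ex|\widehat M_{ab}|^2=o(1)\;.
\label{eq:end}
\end{equation}
Let $\widehat\Phi$ be the loss upon closing $\{a,b\}$ in $\widehat S$, so that $\Ex\,\widehat\Phi\le\Phi$. Closing $a$ first shows $\widehat J_a^{\,2}\le\widehat\Phi$. If instead $y=b$ is closed first, then by (\ref{eq:M}) the new current at $a$ has the variance $2|\widehat S_{ab}\widehat V_a|^2/\widehat c_b$. Hence
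\[
\widehat J_b^{\,2}+|\widehat S_{ab}\widehat V_a|^2\le\widehat\Phi\;.
\]
Since $|\widehat S_{ab}|^2\le\widehat c_b$, we get $|\widehat S_{ab}\widehat M_{ab}|\le|\widehat S_{ab}\widehat V_a|+|\widehat J_b|\le(2\widehat\Phi)^{1/2}$.

Jensen's inequality for the analytic function (\ref{eq:one}) of $z$, applied at each step, gives $\Ex\log|\widehat S_{ab}|\ge\log\kappa$. Thus ${\mathbb P}(|\widehat S_{ab}|\le\theta)\le\log\kappa/\log\theta$ for $0<\theta<1$, and
\[
\Ex|\widehat M_{ab}|^2\le2\Phi/\theta^2+\log\kappa/\log\theta\;.
\]
The choice $\theta=\Phi^{1/4}$ (or $\theta\downarrow0$ if $\Phi=0$) proves (\ref{eq:end}).

\smallskip
2) By (\ref{eq:M}) and (\ref{eq:w}), the variance of $M'_{ab}$ in one step is
\[
v_y(h)=\bigl(|S_{ay}V_b|^2+|S_{by}V_a|^2\bigr)/c\;,
\]
and $\Ex|M'_{ab}|^2\ge|M_{ab}|^2+v_y-2|S_{ay}S_{by}J_y|/c$. By (\ref{eq:star}) we also have $\Ex\sum|S_{ay}S_{by}|^2/c\le\Ex|\widehat S_{ab}|^2\le1$. Summing over the steps and using the Cauchy--Schwarz inequality yields
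\begin{equation}
\Ex\sum v_y(h)\le\Ex|\widehat M_{ab}|^2+2\Phi^{1/2}=o(1)\;,\qquad
\Ex\sum v_y(\varphi)\le1+2W^{1/2}\;.
\label{eq:qv}
\end{equation}
The second bound is the same estimate for $\varphi$, where $\Phi(\cC;\varphi)\le\cD(\varphi)\le W$.

\smallskip
3) We follow the evolution of
\[
F=(ShS^*\varphi S)_{ab}=\sum_{x\in\cN}M_{ax}\varphi_xS_{xb}\;.
\]
Adding constants to $h$ and $\varphi$ changes $F$ by a fixed multiple of $S_{ab}$, whose mean is preserved. In computing the mean change of $F$ at the step $y$ we may thus assume $h_y=\varphi_y=0$. By (\ref{eq:one}), (\ref{eq:M}) and (\ref{eq:w}),
\begin{align*}
\Ex F'-F&=\frac1c\sum_{x\ne y}\varphi_x
\Bigl(S_{ay}\overline{S_{xy}}\,S_{xb}J_y(h)+|S_{xy}|^2S_{by}V_a(h)\Bigr)\\
&=\frac1c\Bigl(S_{ay}M_{by}(\varphi)J_y(h)+S_{by}V_a(h)J_y(\varphi)\Bigr)\;.
\end{align*}
We insert $M_{by}(\varphi)=V_b(\varphi)-\bar sS_{by}J_y(\varphi)/c$ and use $|S_{ay}S_{by}|\le c$, obtaining
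\[
|\Ex F'-F|\le\sqrt{v_y(\varphi)\gamma_y(h)}+\sqrt{v_y(h)\gamma_y(\varphi)}+\sqrt{\gamma_y(h)\gamma_y(\varphi)}\;.
\]
Now $\Ex\sum\gamma_y(h)\le\Phi$ and $\Ex\sum\gamma_y(\varphi)\le W$. Together with (\ref{eq:qv}) this shows that the initial value $F_0$ satisfies $|\Ex\widehat F-F_0|=o(1)$.

\smallskip
4) It remains to evaluate the two ends. At the start, replacing $\varphi$ by $1$ gives $(Sh)_{ab}$, so that
\[
|F_0-h_bS_{ab}|\le\|(1-\varphi)S\delta_b\|\le\kappa^2/2\;.
\]
At the end $\varphi=1_{\{a,b\}}$ on the open channels, and
\[
\widehat F=(h_a+\widehat J_a)\widehat S_{ab}+\widehat M_{ab}\widehat S_{bb}\;.
\]
By (\ref{eq:end}) and $\Ex\,\widehat S_{ab}=S_{ab}$, we have $|\Ex\widehat F-h_aS_{ab}|=o(1)$. Altogether,
\[
\kappa^2\le|h_a-h_b||S_{ab}|\le\kappa^2/2+o(1)\;,
\]
so $\Phi$ cannot be arbitrarily small.\qed

\noindent
{\bf Proof} of Lemma~\ref{lm7}. Let $L=6R$ and
\[
A=\Lambda_R\;,\qquad B=\{x\in\Lambda_{3R}\mid x_1>2R\}\;,\qquad Q=\Lambda_{4R}\;.
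\]
Choose $\Gamma$ as in Lemma~\ref{lm4}, at distance $\ge\sqrt\ell$ from the two contours $|x|=R$ and $|x|=2R$. We close $\Gamma$, and then all that is left of $Q\setminus(A\cup B)$. Let $q=\|1_BS1_A\|_2$ in the resulting network. We claim that
\begin{equation}
\Ex\,q\to0\qquad(R\to\infty)\;.
\label{eq:q}
\end{equation}

This suffices. Indeed, the closed set contains the annulus $\Lambda_{2R}\setminus\Lambda_R$. Since closings preserve the means of the entries, convexity of the norm gives
\[
\Ex\|1_{B\setminus\Gamma}S^{\Lambda_{2R}\setminus\Lambda_R}1_{A\setminus\Gamma}\|_2\le\Ex\,q\;.
\]
The same argument applies to the three rotated copies of $B$, and the four cover $\Lambda_{3R}\setminus\Lambda_{2R}$. The other entries contributing to $t_R$ have an index in $\Gamma$ or outside $\Lambda_{3R}$. By (\ref{eq:loc2}) they contribute $O(R^{-\infty})$ to $\Ex\,t_R^2$.

To prove (\ref{eq:q}), let $f_X=\max(0,1-\dist(\cdot,X)/R)$, and set $\varphi=f_{\Lambda_{5R}}$ and $h=h_L/3L$ with $j=1$. In the homogeneous network, $f_A$, $f_B$ and $\varphi$ have Dirichlet forms bounded uniformly in $R$; here the dimension enters. On the channels now open, $f_A=1_A$ and $f_B=1_B$. After any further finite sequence of moves in $A\cup B$ we have
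\begin{equation}
\begin{gathered}
\Ex\bigl(\cD(1_A)+\cD(1_B)+\cD(\varphi)\bigr)\le C\;,\\
\Ex\,\Phi(\Lambda_L;h)\le\varepsilon_R\;,\qquad
\Ex\|1_{\Lambda_{5R}^c}S1_Q\|_2^2\le\varepsilon_R\;,
\end{gathered}
\label{eq:three}
\end{equation}
where $\varepsilon_R\to0$, and $C,\varepsilon_R$ do not depend on the moves. The first two bounds follow from Lemmas~\ref{lm3} and \ref{lm4}. The third holds in $S^\Gamma$ by (\ref{eq:cell}). It persists under moves in $Q$, because for $x\notin Q$ the mean of $\|1_QS\delta_x\|^2=1-\|1_{Q^c}S\delta_x\|^2$ does not increase, by Lemma~\ref{lm3}(ii).

Suppose (\ref{eq:q}) fails. Since $\Ex\,q^2\le\Ex\,\cD(1_A)\le C$, there is $\kappa_0>0$ with ${\mathbb P}(q^2\ge\kappa_0)\ge\kappa_0$ for arbitrarily large $R$. All constants in the rest of the proof are independent of $R$.

By Markov's inequality and (\ref{eq:three}), the hypotheses of Lemma~\ref{lm5} hold for $A$ and $Y=B$ with probability at least $\kappa_0/2$. On this event we perform its moves. With probability at least some $\kappa_1>0$ they leave a single $a\in A$ open, with $\|1_BS\delta_a\|\ge\kappa_1$. We use Markov's inequality for $\cD(1_B)$ and apply Lemma~\ref{lm5} again, now to $B$ and $Y=\{a\}$. With probability at least some $\kappa\in(0,1/18)$ we are then left with $a\in A$ and $b\in B$ such that $|S_{ab}|\ge\kappa$. Note that $|h_a-h_b|\ge R/3L=1/18$.

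Choose $W$ so that ${\mathbb P}(\cD(\varphi)>W)\le\kappa/2$, and let $\gamma$ be given by Lemma~\ref{lm6}. For large $R$, (\ref{eq:three}) shows that with positive probability all hypotheses of that lemma hold for $\cC=\Lambda_L$, and yet $\Phi(\Lambda_L;h)<\gamma$. This is a contradiction.\qed

Before turning to Lemma~\ref{lm8} we estimate the escape from a single channel.

\begin{lem}\label{lm12}
Let $S$ be homogeneous and $p_L=\|1_{\Lambda_L^c}S^{\Lambda_L\setminus\{0\}}\delta_0\|$. Then $\Ex\,p_L^{1/2}=O(L^{-\infty})$ along $L=4^k$.
\end{lem}

\noindent
{\bf Proof.} Let $\cC_1=\Lambda_L\setminus\{0\}$, $Y=\Lambda_{2L}\setminus\Lambda_L$, $\cC_2=\Lambda_{4L}\setminus\Lambda_{2L}$ and $X=\Lambda_{4L}^c$. Set $\widetilde S=S^{\cC_1\cup\cC_2}$. We close $Y$ last, use (\ref{eq:close}), and average over a common rotation of the phases in $Y$. Lemma~\ref{lmA} gives
\[
\Ex\,p_{4L}^{1/2}\le\Ex\|1_X\widetilde S\delta_0\|^{1/2}
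+C\,\Ex\bigl(\|1_Y\widetilde S1_X\|_2\,\|1_Y\widetilde S\delta_0\|\bigr)^{1/2}\;.
\]
The ring $Y$ has width $L$. By Lemma~\ref{lm11}, each of
\[
\|(\widetilde S-S^{\cC_1})\delta_0\|\;,\qquad\|1_XS^{\cC_1}\delta_0\|\;,\qquad
\|(\widetilde S-S^{\cC_2})1_X\|_2
\]
thus has a second moment $\le C\e^{-\mu L}$. Moreover $\|1_YS^{\cC_1}\delta_0\|\le p_L\le1$ and $\|1_YS^{\cC_2}1_X\|_2\le t_{2L}$. Since $p_L$ and $t_{2L}$ are independent,
\[
\Ex\,p_{4L}^{1/2}\le C\,\Ex\,t_{2L}^{1/2}\cdot\Ex\,p_L^{1/2}+C\e^{-\mu L}\;.
\]
The factor $C\,\Ex\,t_{2L}^{1/2}$ tends to zero by Lemma~\ref{lm7}, and the claim follows by iteration.\qed

\noindent
{\bf Proof} of Lemma~\ref{lm8}. For $X\subset\ZZ^2$ let $K^X=(1-SZ1_X)^{-1}S$. If $X'\subset X$,
\begin{equation}
K^X-K^{X'}=K^{X'}Z1_{X\setminus X'}K^X=K^XZ1_{X\setminus X'}K^{X'}\;.
\label{eq:res}
\end{equation}
We record three facts.

(a) $|K^X(u,v)|\le1$ for $u,v\notin X$. Indeed, $\psi=K^X\delta_v$ solves $\psi=S(\delta_v+Z1_X\psi)$, so that $\|\psi\|^2\le1+\|1_X\psi\|^2$.

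(b) For $u\in X$ and $X'=X\setminus\{u\}$, (\ref{eq:res}) gives
\[
K^X(u,v)=\frac{K^{X'}(u,v)}{1-z_uK^{X'}(u,u)}\;,
\]
and likewise in the second argument. With (a), the average of $|K^X(u,v)|^{1/2}$ over $z_u$ and $z_v$ alone is bounded by a universal constant.

(c) $K^X$ is analytic in each $z_u$ on the closed disk. By subharmonicity, $\Ex|K^X(u,v)|^{1/4}\le\Ex|K(u,v)|^{1/4}$ if $X$ has a finite complement.

Let $B=\Lambda_L$ and, for $u\notin B$, let $O_u=\ZZ^2\setminus(B\cup\{u\})$. By (\ref{eq:res}),
\begin{align*}
K(0,y)&=K^B(0,y)+\sum_{u\notin B}K^B(0,u)z_uK(u,y)\;,\\
K(u,y)&=K^{O_u}(u,y)+\sum_{v\in B\cup\{u\}}K(u,v)z_vK^{O_u}(v,y)\;.
\end{align*}
Set $f(y)=\Ex|K(0,y)|^{1/4}$ and $\rho(u)=(\Ex|K^B(0,u)|^{1/2})^{1/2}$. We insert the second line into the first and average over the phases in $B\cup\{u\}$, on which $K^{O_u}$ does not depend. By the Cauchy--Schwarz inequality, (b) and (c),
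\begin{equation}
f\le\rho+\varpi*f\;,\qquad\varpi=C\sum_{u\notin B}\rho(u)1_{B\cup\{u\}}\;,
\label{eq:SL}
\end{equation}
with a universal $C$.

From $K^B=S+K^BZ1_BS$ and (b) we get $\rho(u)\le CL\e^{-\mu_0|u|/8}$ for $|u|>2L$, uniformly for $\varepsilon\le1$. For $L<|u|\le2L$, (b) gives $\rho(u)^2\le C\,\Ex|K^{B\setminus\{0\}}(0,u)|^{1/2}$. As $S\to S_0$ the integrand, which is at most $1$, converges almost surely to $|(S_0^{B\setminus\{0\}})_{0u}|^{1/2}\le p_L^{1/2}$. By Lemma~\ref{lm12} we can therefore fix first $L=4^k$ and then $\varepsilon$ so that
\[
\sum_v\varpi(v)\e^{|v|/L}\le1/2\;.
\]
Since $f$ and $\rho$ are bounded by (b), iterating (\ref{eq:SL}) yields $f(y)\le C\e^{-|y|/L}$.\qed

\appendix
\numberwithin{equation}{section}
\section{Appendix}

The first lemma is a form of the weak $L^1$ bound of \cite{AENSS}.

\begin{alem}\label{lmA}
Let $B$ be a contraction on a finite dimensional Hilbert space, $v$ a vector in it, and $X$ an operator from it to another Hilbert space. With a universal $C$,
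\[
\int_0^{2\pi}\|X(1-\e^{\i\theta}B)^{-1}v\|^{1/2}\,d\theta\le C\|X\|_2^{1/2}\|v\|^{1/2}\;.
\]
\end{alem}

\noindent
{\bf Proof.} The function $F(\zeta)=\langle v,(1-\zeta B)^{-1}v\rangle$ has $\Re F\ge0$ on the unit disk, so $|F|^{1/2}\le\sqrt2\Re F^{1/2}$. The mean value property, Fatou's lemma and polarization give the claim for $X=\langle u,\cdot\,\rangle$. In general take $u=X^*g$, with $g$ a standard complex Gaussian vector in the range of $X$, and average over $g$.\qed

\noindent
{\bf Proof} of Lemma~\ref{lm9}. i) Taking the imaginary part of $\langle\psi,G_0(k)^{-1}\psi\rangle$ for $\psi=G_0(k)e$ gives
\begin{equation}
1-|S(k)|^2=4\lambda\eta\|G_0(k)e\|^2\;.
\label{eq:A1}
\end{equation}
Hence $\|S\|^2\le1-\eta/C$ for $E+\i\eta$ in a bounded set.

Given $f$, let $u=(1-SZ)^{-1}\iota^*G_0f$ and $\psi=G_0(f+2\i\lambda\iota Zu)$. Then $\iota^*\psi=(1-Z)u$, that is, $\lambda(\omega+\i)\iota^*\psi=-2\i\lambda Zu$. So $\psi$ lies in the domain of $H$ and $(H-E-\i\eta)\psi=f$. This is (\ref{eq:G}). In the Neumann series for $Z(1-SZ)^{-1}$ each term has mean zero, whence $\Ex\,G=G_0$.

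ii) A null vector of $H_0(k)-\i\lambda ee^*-E_0$ would be orthogonal to $e$, as is seen from the imaginary part. So this matrix is invertible for all real $k$. For $E+\i\eta$ near $E_0$, $G_0(k)$ is therefore analytic in a fixed complex strip and depends continuously on the parameters. Thus $G_0$ decays exponentially and $S$ converges as stated. The limit is unitary by (\ref{eq:A1}). It is symmetric because $S(k)=(1+\i\lambda g(k))/(1-\i\lambda g(k))$ for $\eta>0$, where $g$ is the function in (\ref{eq:rec}).

We pass from fractional to second moments as in \cite{Gr}. Let $\psi=K^{\ZZ^2\setminus\{x\}}\delta_x$ and $r=\sum_{y\ne x}|\psi(y)|^2$. As in (a) above, $|\psi(x)|^2+r\le(1-\eta/C)(1+r)$, so that $1-|\psi(x)|^2\ge\eta(1+r)/C$. Since $K\delta_x=\psi/(1-z_x\psi(x))$, averaging over $z_x$ gives
\[
\eta\,\Ex|K(y,x)|^2=\eta\,\Ex\frac{|\psi(y)|^2}{1-|\psi(x)|^2}
\le C\,\Ex|\psi(y)|^{1/4}\le C\,\Ex|K(y,x)|^{1/4}\;,
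\]
the last step by (c). By (\ref{eq:G}) and (\ref{eq:K}) we conclude that
\begin{equation}
\Ex\|G(x,y)\|^{1/4}\le C\e^{-\mu|x-y|}\;,\qquad\eta\,\Ex\|G(x,y)\|^2\le C\e^{-\mu|x-y|}
\label{eq:A2}
\end{equation}
for $0<\eta\le\eta_0$ and $E$ in the closure of some interval $\Delta\ni E_0$.

For continuous $f$ of compact support in $\Delta$, $f(H)$ is the strong limit of $(\eta/\pi)\int f(E)GG^*dE$. The second bound in (\ref{eq:A2}) and Fatou's lemma then give (\ref{eq:mg}) for such $f$. The bound extends to Borel functions vanishing off $\Delta$, since either supremum computes the total variation on $\Delta$ of the spectral measures.

It remains to treat the Fermi projections at the endpoints of $\Delta$. A fixed $E\notin\Sigma$ is almost surely not an eigenvalue, because $\Ex\,G(0,0)$ stays bounded as $\eta\downarrow0$. Hence
\[
P(x,y)=-\frac1{2\pi}\int_\RR G(x,y)\,d\eta\qquad(x\ne y)\;.
\]
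For $|\eta|\le\eta_0$ we use $\|G(x,y)\|\le|\eta|^{-3/4}\|G(x,y)\|^{1/4}$ and the first bound in (\ref{eq:A2}), together with its adjoint. For $|\eta|>\eta_0$ the Combes--Thomas estimate and one resolvent expansion in $H_0$ give $\|G(x,y)\|\le C\eta^{-2}\e^{-\mu|x-y|}$. As in \cite{AG} we obtain
\begin{equation}
\Ex\|P(x,y)\|\le C\e^{-\mu|x-y|}\;,
\label{eq:A3}
\end{equation}
which completes the proof of (\ref{eq:mg}).\qed

\noindent
{\bf Proof} of Lemma~\ref{lm10}. i) We use the following result of \cite{EGS} (Theorem~1 and the appendix there). Let $H$ be self-adjoint on $\ell^2(\ZZ^2)$, with exponentially decaying off-diagonal entries. Suppose that its eigenvalues in $\Delta$ have finite multiplicity and that, for some $\mu,p>0$ and with $f$ as in (\ref{eq:mg}),
\[
\sup_f\sum_{x,y}|f(H)(x,y)|(1+|x|)^{-p}\e^{\mu|x-y|}<\infty\;.
\]
Then the limits defining $\sigma_E$ exist, and $\sigma_E=\sigma_B$ for $E\in\Delta$. Moreover $2\pi\sigma_B$ is an integer, which is unchanged if the $\chi_j$ are translated.

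Our setting is brought to this form by placing the $n$ orbitals side by side along the $x_1$-axis. The displayed condition holds almost surely by Theorem~\ref{thm1}, and $\sigma_B$ is non-random by ergodicity.

As for the multiplicity, the eigenvalues outside $\Sigma$ are almost surely simple (cf.\ \cite{JL}). An eigenfunction for $E\notin\Sigma$ cannot vanish at all $(x,e)$, since $H_0-\i\lambda\iota\iota^*-E$ is invertible. So $E$ is an atom of the spectral measure of some $|x,e\rangle$. If $E$ were degenerate, another eigenfunction would vanish at $(x,e)$, and $E$ would also be an eigenvalue of $H|_{\omega_x=0}$. Those eigenvalues form a countable set which does not depend on $\omega_x$. The average over $\omega_x$ of the spectral measure of $|x,e\rangle$ is absolutely continuous \cite{SW}, so this event has probability zero.

ii) The bound (\ref{eq:A3}) holds uniformly on a mobility gap, by definition. It also holds locally uniformly along the path, including at $\lambda=0$. Indeed, its proof used only the decay of $G_0$ and Lemma~\ref{lm8}, and $S$ depends continuously on the parameters.

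At each fixed value of the parameters, $E$ is almost surely not an eigenvalue. For $\lambda>0$ this is because $d\nu$ has no atoms, which was derived from Lemma~\ref{lm9} alone; for $\lambda=0$, $E$ lies in a spectral gap. By strong resolvent convergence, $P$ is then almost surely strongly continuous at that value.

Write $\sigma_B$ as a sum of products $P(x,y)P(y,z)P(z,x)$ over triples which straddle both coordinate axes. By (\ref{eq:A3}) and H\"older's inequality the expectations of its terms are dominated by a summable sequence, so $\Ex\,\sigma_B$ is continuous. It takes values in $\ZZ/2\pi$ by (i), or at $\lambda=0$ as a Chern number. Hence it is constant.\qed

\end{document}
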